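\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\proof}{\par\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1} }

\title{Sharp Nekhoroshev Exponents Beyond Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the optimal Nekhoroshev exponent, to leading order in the number $n$ of degrees of freedom, for an open class of non--convex Hamiltonians. If the Hessian on the energy surface has Witt index one, stability holds with exponent $1/(mn)$, where $m-1$ is the largest steepness index, and we construct analytic perturbations whose orbits drift at a matching speed. In particular, every three--jet non--degenerate Hamiltonian which is not quasi--convex has optimal exponent between $1/(3n)$ and $1/(3(n-3))$; the known lower bound was $2^{1-n}/n$. We also show that no law $c/n$ holds generically: for almost every Hamiltonian of Witt index $\nu\ge1$ the exponent is at most $C/(\nu n)$.
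\end{abstract}

\section{Introduction and results}

{\it {\bf A}. Motivations.} Consider a real--analytic Hamiltonian
$$
H(I,\varphi)=h(I)+\e f(I,\varphi),\qquad (I,\varphi)\in U\times\T^n,
$$
with $U\subseteq\R^n$ open, $n\ge3$ and $\omega=\nabla h\ne0$. The function $h$ is {\sl steep}, with indices $\alpha_1,\dots,\alpha_{n-1}\ge1$, if
$$
\max_{0\le\eta\le\xi}\ \min_{u\in L,\ \|u\|=\eta}\|\pi_L\omega(I+u)\|\ge c\,\xi^{\alpha_j}
$$
for all $I$, all $j$--dimensional subspaces $L\perp\omega(I)$ and all small $\xi$; here $\pi_L$ is the orthogonal projection. Nekhoroshev \cite{N77} proved that the actions of a steep system move by $O(\e^b)$ during a time $\exp(c\e^{-a})$. The main quantitative question of the theory is the true size of $a$, and above all its dependence on $n$.

For quasi--convex $h$ the answer is known. One can take $a=b=1/(2n)$ \cite{L,LN,P}. At the expense of $b$, the exponent $a$ can be brought close to $1/(2(n-2))$ \cite{BM,ZZ}, which matches the examples of Bessi \cite{Be} and Zhang \cite{Z}.

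For steep $h$, Guzzo, Chierchia and Benettin \cite{GCB} obtained
\begin{equation}\label{gcb}
a=\frac1{2n\,\alpha_1\cdots\alpha_{n-2}}
\end{equation}
and conjectured that this value is optimal. The construction of unstable orbits testing the steep exponents is singled out as an open problem in \cite{BMM}. Even the simplest non--convex class is poorly understood. It consists of the {\sl three--jet non--degenerate} functions, for which
$$
\omega\cdot v=D^2h(v,v)=D^3h(v,v,v)=0\quad\Longrightarrow\quad v=0 .
$$
This is the standard test for steepness in applications \cite{BFG,CFG}. If such an $h$ is not quasi--convex, then (\ref{gcb}) gives $2^{1-n}/n$. We shall see that its true exponent is asymptotic to $1/(3n)$.

\medskip\noindent
{\it {\bf B}. Statement of the results.} Let $Q_I$ be the restriction of $D^2h(I)$ to $\omega(I)^\perp$. Its {\sl Witt index} $\nu(I)$ is the largest dimension of a subspace on which $Q_I$ vanishes identically. Quasi--convexity means $\nu=0$. The open condition $\nu\le1$ means that $Q_I$ is definite on some hyperplane of $\omega(I)^\perp$. It holds for all three--jet non--degenerate functions, because a cubic form has a non--trivial zero on every plane. It also holds for all isoenergetically non--degenerate functions if $n\le4$.

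For $D\subset U$ compact, $|f|_{r_0,s_0}$ denotes the Fourier norm $\sum_k\sup|f_k|\,e^{|k|s_0}$, the suprema being taken on the complex $r_0$--neighbourhood of $D$.

\begin{theorem}\label{t1}
Let $h$ be steep, with $\nu\le1$ on $U$, and put
$$
m=1+\max_j\alpha_j,\qquad a=\frac1{mn}.
$$
Given $D,r_0,s_0$, there are $\e_0,c,C>0$ such that, if $\e<\e_0$ and $|f|_{r_0,s_0}\le1$, every solution with $I_0\in D$ satisfies
$$
\|I_t-I_0\|\le C\e^{a}\qquad\mbox{for}\qquad |t|\le\exp(c\,\e^{-a}).
$$
\end{theorem}

For $m=2$ this is the quasi--convex theorem. To discuss optimality, let $a(h)$ be the supremum of the numbers $a$ with the following property: given $D,r_0,s_0$ and $d>0$, for all small $\e$ and all $f$ with $|f|_{r_0,s_0}\le1$, the solutions with $I_0\in D$ satisfy $\|I_t-I_0\|\le d$ for $|t|\le\exp(\e^{-a})$. An upper bound on $a(h)$ thus requires a drift of size independent of $\e$.

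When $\nu\le1$, let $m(h)$ be the least $m$ such that $h$ is steep near each point with all indices equal to $m-1$, and $m(h)=\infty$ if there is none. A statement holds for {\sl almost every} $h$ if, for each analytic $h_0$ and each degree $d\ge n+2$, it holds for $h_0+P$ for Lebesgue almost every polynomial $P$ of degree at most $d$.

\begin{theorem}\label{t2}
Let $n\ge4$.

\noindent{\rm(i)} If $h$ is three--jet non--degenerate and not quasi--convex on $U$, then
$$
\frac1{3n}\le a(h)\le\frac1{3(n-3)} .
$$
{\rm(ii)} For each integer $m\ge3$ there is a polynomial $h$ on a ball, with $\nu=1$ and $m(h)=m$, such that
$$
\frac1{mn}\le a(h)\le\frac1{m(n-3)} .
$$
{\rm(iii)} For almost every $h$ with $\nu\le1$ and $m=m(h)\ge3$,
$$
\frac1{mn}\le a(h)\le\frac1{m\,\big(n-\frac32(m-1)\big)}\qquad\mbox{if }\ \tfrac32(m-1)<n ,
$$
and, whatever the size of $m$,
$$
\frac1{4n\min(m,n)}\le a(h)\le\frac{16}{n\min(m,n)} .
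$$
\end{theorem}

The upper bounds come from a construction which works in every signature.

\begin{theorem}\label{t3}
Let $n\ge4$.

\noindent{\rm(i)} If $h$ is steep and $Q_I$ is indefinite at some point, then $a(h)\le1/(3(n-3))$.

\noindent{\rm(ii)} There is an absolute constant $C$ such that, for almost every $h$, if some $Q_I$ has at least $\nu\ge1$ eigenvalues of each sign, then $a(h)\le C/(\nu n)$.

\noindent{\rm(iii)} For $n\ge6$ there is a non--empty open set of functions $h$ on a ball, all with $\nu=1$, such that $a(h)\le1/\lfloor n^2/4\rfloor$ for every $h$ in it, and $a(h)\ge1/(n(2n+5))$ for almost every $h$ in it.
\end{theorem}

By (i) and \cite{ZZ}, for $n\ge6$ a steep function with an indefinite $Q_I$ has a strictly smaller exponent than any quasi--convex function. Since steepness is generic \cite{N73}, parts (ii) and (iii) show that the law $a\sim c/n$ fails robustly among steep systems. When both signs occur in comparable numbers, almost every $h$ has $a(h)=O(n^{-2})$.

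Two questions are left open. For $\nu\ge2$ we prove no stability estimate matching Theorem~\ref{t3}(ii), and for $\nu=1$ we do not close the gap between $n$ and $n-3$. As in the convex examples, our perturbations depend on $\e$.

\medskip\noindent
{\it {\bf C}. Quantitative formulation.} All the upper bounds are consequences of the next result.

\begin{theorem}\label{t4}
Write $I=(x,J)\in\R\times\R^{n-1}$ and let $m\ge3$, $p\ge1$. Suppose that a level $\{h=E\}$ contains a $p$--dimensional analytic manifold $S$ on which $Q_I$ is non--degenerate and
$$
\partial_xh=\dots=\partial_x^{m-1}h=0,\qquad \partial_x^mh\ne0 .
$$
Given $s_0$, there are $c,C>0$ such that for every small $\e$ there are a trigonometric polynomial $f(\varphi)$, with $|f|_{s_0}\le1$, and an orbit of $h+\e f$ with
$$
\|I_t-I_0\|\ge c\qquad\mbox{for some}\qquad |t|\le\exp\big(C\e^{-1/(mp)}\big).
$$
\end{theorem}

To apply it we use the following notions. Let $L\perp\omega(I)$ be a subspace on which $Q_I$ has a one--dimensional kernel $\R v$. We call $(I,L)$ a {\sl contact} of {\sl rank} $\dim L$. Write $L=\R v\oplus L_0$. There is a unique germ of curve $\gamma(s)\in I+sv+L_0$ through $I$ with $\omega(\gamma(s))\perp L_0$, and $\gamma'(0)=v$. Expand
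\begin{equation}\label{contact}
h(\gamma(s))=h(I)+g_ms^m+\dots\quad(g_m\ne0),\qquad \omega(\gamma(s))=\sum_{l\ge0}\omega_ls^l .
\end{equation}
The number $m\in\{3,4,\dots,\infty\}$ is the {\sl order} of the contact. The contact is {\sl regular} if $m<\infty$, $Q_I$ is non--degenerate and $\omega_0,\dots,\omega_{m-2}$ are linearly independent.\footnote{These notions do not depend on $L_0$. The restriction of $h$ to $I+L$ has a singularity of type $A_{m-1}$, and the independence says that the first derivatives of $h$ span its local algebra.}

\begin{corollary}\label{cor}
If $h$ has a regular contact of rank $j$ and order $m$, with $j+m\le n$, then $a(h)\le 1/\big(m(n+1-j-m)\big)$.
\end{corollary}

\noindent
{\it {\bf D}. On the proofs.} The product in (\ref{gcb}) arises because one index is lost at each multiplicity of resonance. If $\nu\le1$, then on every fast drift plane $h$ is convex in all directions but one. Minimizing over these directions leaves a function of one variable, the {\sl profile} of the plane. Profiles increase when the plane shrinks. We show that this monotonicity, together with conservation of energy, prevents the losses from accumulating. The proof also uses confinement by energy \cite{BG}, periodic approximation \cite{L}, its iteration \cite{Ni04}, and P\"oschel's lattice volumes and normal forms \cite{P}.

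The unstable orbits follow Arnold's mechanism \cite{A}. As in \cite{Be,Z}, they move along a path on which many harmonics are nearly resonant. The new point is the choice of the pendulum. At a contact of order $m$ its separatrix has width $\e^{1/m}$ instead of $\e^{1/2}$, and it modulates the other frequencies by the same amount. It therefore sweeps through resonances of much lower order. This is akin to the modulational diffusion of \cite{CLSV}. The shadowing is a degree argument in the spirit of Easton's windows \cite{E}. Prevalence was introduced in this subject by Niederman \cite{Ni07}.

\medskip\noindent
{\it {\bf E}.} Sections 2, 3 and 4 contain the geometric part, the analytic part and the confinement argument for Theorem~\ref{t1}. Theorem~\ref{t4} is proved in \S5 and the remaining statements in \S6. The appendices treat the generic properties used there.

\section{Geometry of drift planes and resonances}

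\subsection{Local setting}

Fix $I^*$ with $\nu(I^*)\le1$ and put $\omega^*=\omega(I^*)$. Changing $H$ into $-H$ if necessary, we find a unit vector $e\perp\omega^*$ such that $D^2h(I^*)$ is positive definite on $\{\omega^*,e\}^\perp$. Choose $\theta>0$ such that, on a fixed ball around $I^*$,
\begin{equation}\label{conv}
D^2h(u,u)\ge c\|u\|^2\qquad\mbox{if}\qquad |u\cdot\omega^*|,\ |u\cdot e|\le\theta\|u\| .
\end{equation}
Let $M\ge1$ be a Lipschitz constant of $\omega$ there, let $s(I)=e\cdot(I-I^*)$, and let $\delta\ll\theta$ be small. The number $E$ will be the energy of the orbit under study.

A large constant $B$ will be fixed in \S4. In \S\S2--4 the constants $c,C$ do not depend on $B$, while $c_B$ may depend on it. None of them depends on $\e$ or on the parameters $K,R$ below. The sign $\asymp$ means equality up to factors $c,C$.

\subsection{Profiles}

By a {\sl plane} we mean an affine subspace $F=I+L$ with $\|I-I^*\|\le\delta$ and $\|\pi_L\omega^*\|\le\delta$. We call it {\sl convex} if $\|\pi_Le\|<\theta$ and {\sl inclined} otherwise. By (\ref{conv}), $h$ is uniformly convex on convex planes.

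On an inclined plane, $h$ is uniformly convex on each slice $\{s(I)=s\}$. For $|s|\le\delta$ the slice passes within $C\delta$ of $I^*$, and the gradient along it is $O(\delta)$ there. So $h$ has a unique minimum point $\gamma_F(s)$ on the slice, within $C\delta$ of $I^*$. The {\bf profile} of $F$ is
$$
g_F(s)=h(\gamma_F(s))-E .
$$
The derivatives of $\gamma_F$ and $g_F$ of each order are bounded uniformly in $F$. For inclined planes we clearly have
\begin{equation}\label{mono}
F'\subseteq F\quad\Longrightarrow\quad g_{F'}\ge g_F .
\end{equation}
Since $\pi_L\omega(\gamma_F)=g_F'\,\pi_Le$, convexity on the slices gives, for $X\in F$ with $\|X-I^*\|\le\delta$ and $s=s(X)$,
\begin{equation}\label{prof}
\begin{aligned}
h(X)-E-g_F(s)&\asymp\|X-\gamma_F(s)\|^2,\\
\|\pi_L\omega(X)\|&\asymp\|X-\gamma_F(s)\|+|g_F'(s)| .
\end{aligned}
\end{equation}

\begin{lemma}\label{diam}
Let $X(t)$ be a curve in a plane $F$, within $\delta$ of $I^*$, and let $\Delta$ be the interval covered by $s(X(t))$. Suppose that $|h(X(t))-E|\le w^2$ for all $t$ and $\|\pi_L\omega(X(t_0))\|\le2w$ for some $t_0$. Then the diameter of the curve is at most $Cw$ if $F$ is convex, and at most $C(w+|\Delta|)$ if $F$ is inclined.
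\end{lemma}
\proof In the first case $d=\|X(t)-X(t_0)\|$ satisfies $cd^2-2wd\le2w^2$. In the second, (\ref{prof}) gives $|g_F|\le Cw^2$ and $|g_F'|\le Cw$ at $s(X(t_0))$. Hence $|g_F|\le C(w+|\Delta|)^2$ on $\Delta$, and by (\ref{prof}) the curve stays within $C(w+|\Delta|)$ of $\gamma_F(\Delta)$. \qed

Let $m\ge2$ be an integer and $0<R\le1$. We say that a profile $g$ has {\bf type} $(m,R)$ if
$$
\max_{1\le l\le m}|g^{(l)}(s)|\ge R\qquad\mbox{for all }|s|\le\delta .
$$

\begin{lemma}\label{type}
Suppose that all contacts at $I^*$ have order at most $m$. Then, for $\delta$ small, all profiles have type $(m,R)$ with a fixed $R>0$, and $h$ is steep near $I^*$ with all indices equal to $m-1$. Conversely, a contact of rank $j$ and order $m$ forces $\alpha_j\ge m-1$.
\end{lemma}
Thus, when $\nu\le1$, $m(h)$ is the supremum of the orders of the contacts, or $2$ if there are none.

\smallskip
\proof Let $F=I^*+L$ be inclined, with $L\perp\omega^*$. Either $g_F''(0)\neq0$, or $(I^*,L)$ is a contact whose order is that of $g_F-g_F(0)$ at $0$. These planes form a compact set. By continuity, $\max_{2\le l\le m}|g_F^{(l)}(s)|\ge R$ for all inclined planes if $\delta$ is small.

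Steepness is obvious on convex planes. Let $F=I+L$ be inclined, with $L\perp\omega(I)$. For $|s-s(I)|\le\xi$, the function $g_F'$ differs by $O(\xi^m)$ from a polynomial of degree less than $m$ with a coefficient bounded below. Factoring this polynomial, we see that $|g_F'|\ge c\xi^{m-1}$ outside at most $m-1$ intervals, whose lengths are a small fixed fraction of $\xi$. Choose $\eta\le\xi$ such that the sphere of radius $\eta$ around $I$ stays at distance $c\xi$ from the images of these intervals under $\gamma_F$. By (\ref{prof}), $\|\pi_L\omega\|\ge c\xi^{m-1}$ on this sphere.

For the converse, the curve $\gamma$ in (\ref{contact}) meets every small sphere around $I$, and $\pi_L\omega(\gamma(s))=O(s^{m-1})$. \qed

We write $\|g\|_\Delta=\max_\Delta|g|$.

\begin{lemma}\label{poly}
Let $g$ be a profile of type $(m,R)$ and let $\Delta'\subseteq\Delta$ be intervals with $|\Delta|\le cR$. Then
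\begin{align}
\|g\|_\Delta&\ge cR|\Delta|^m,\label{low}\\
\|g\|_\Delta&\le C(|\Delta|/|\Delta'|)^m\|g\|_{\Delta'},\label{doub}\\
\|g^{(l)}\|_\Delta&\le C|\Delta|^{-l}\|g\|_\Delta\qquad(l=1,2).\label{mark}
\end{align}
\end{lemma}
\proof The Taylor polynomial of degree $m$ of $g$ at a point of $\Delta'$ satisfies the three inequalities, and it satisfies (\ref{low}) on $\Delta'$ as well. On an interval of length $d$ containing that point, the $l$--th derivative of the remainder is $O(d^{m+1-l})$. By (\ref{low}) this is negligible for $d\le cR$. \qed

\subsection{Small divisors}

In this paper a {\sl $K$--lattice} is a lattice $\Lambda=\langle\Lambda\rangle\cap\Z^n$ whose real span $\langle\Lambda\rangle$ is generated by integer vectors of length at most $K$. We write $\pi_\Lambda$ for $\pi_{\langle\Lambda\rangle}$ and $|\Lambda|$ for the covolume, with $|\{0\}|=1$. Put
$$
V(\Lambda)=|\Lambda|\,K^{-\dim\Lambda},\qquad\mbox{so that}\qquad K^{-n}\le V(\Lambda)\le1 .
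$$
A subspace, or a plane parallel to it, is {\sl admissible} if the subspace is generated by integer vectors of length at most $C_nBK$. The constant $C_n\ge1$ depends only on $n$ and comes from the next proof.

\begin{lemma}\label{arith}
Let $\Lambda$ be a $K$--lattice and $0\ne u\in\langle\Lambda\rangle$. There are an admissible hyperplane $L^+$ of $\langle\Lambda\rangle$, a $K$--lattice $\Lambda'\subset L^+$ and a number $\rho$ such that
\begin{equation}\label{rho}
c_B\frac{V(\Lambda)}{V(\Lambda')}\le\rho\le\frac1{4B},\qquad \|\pi_{L^+}u\|\le\rho\|u\|,
\end{equation}
and with the following property. If $u'\in\langle\Lambda\rangle$, $\|u'\|\ge\|u\|$ and $\|\pi_{L^+}u'\|\le B\rho\|u\|$, then
\begin{equation}\label{div}
|k\cdot u'|\ge2BK\rho\|u\|\qquad\mbox{for }k\in\Lambda\setminus\Lambda',\ \|k\|\le K .
\end{equation}
If $\Lambda=\Z^n$, then $\rho\le1/(4BK)$.
\end{lemma}
\proof Put $N=4BK$. By Minkowski's theorem, the dual lattice $\Lambda^*\subset\langle\Lambda\rangle$ contains non--zero vectors within $1/N$ of the line $\R u$. Let $q$ be a shortest one. It is primitive, and $\|q\|\ge1/K$ because $\Lambda$ is a $K$--lattice; if $\Lambda=\Z^n$, then $\|q\|\ge1$. Set
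$$
L^+=\langle\Lambda\rangle\cap q^\perp,\qquad \Lambda^+=\Lambda\cap L^+,\qquad \rho=\frac1{N\|q\|} .
$$
Let $\Lambda'$ be the $K$--lattice spanned by the vectors of $\Lambda^+$ of length at most $K$. The upper bounds on $\rho$ and on $\|\pi_{L^+}u\|$ are immediate.

For $k$ as in (\ref{div}) we have $|k\cdot q|\ge1$. The component of $u'$ along $q$ has length at least $\frac34\|u\|$. Hence
$$
|k\cdot u'|\ge\frac{3\|u\|}{4\|q\|}-KB\rho\|u\|=2BK\rho\|u\| .
$$

The dual of $\Lambda^+$ is $\pi_{L^+}\Lambda^*$. If it contained a vector $q'\ne0$ shorter than $1/(2N)$, a lift $q'+\lambda q\in\Lambda^*$ with $|\lambda|\le\frac12$ would be within $1/N$ of $\R u$ and shorter than $q$. This is impossible. By Mahler's transference inequality, $L^+$ is therefore spanned by vectors of $\Lambda^+$ of length at most $CN$. So $L^+$ is admissible, and
$$
\|q\|\,|\Lambda|=|\Lambda^+|\le|\Lambda'|\,(CN)^{\dim\Lambda-1-\dim\Lambda'} .
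$$
This gives the lower bound on $\rho$. \qed

\section{Normal forms and motion along nested planes}

We use the Normal Form Lemma of \cite[p.~192]{P}. Suppose that $|k\cdot\omega|\ge\gamma$ on a set $D$ for all $k\notin\Lambda$ with $|k|\le K$, and that
$$
|\tilde f|_{r,\sigma}\le\epsilon\le c\gamma r/K,\qquad r\le c\gamma/K,\qquad K\sigma\ge6 .
$$
Then a real--analytic canonical map, defined on the domain of widths $r/2$ and $\sigma/6$, conjugates $h+\tilde f$ to $h+f'+f_*$. The function $f'$ has harmonics in $\Lambda$ and norm at most $2\epsilon$, the norm of $f_*$ is at most $\epsilon e^{-K\sigma/6}$, and the actions move by at most $CK\epsilon/\gamma$.

The map is a product of Hamiltonian flows. Their generators are obtained from $\tilde f$ by Fourier truncations, divisions by $k\cdot\omega$ and Poisson brackets. Hence, if $\tilde f$ has harmonics in a lattice $\Lambda_-\supseteq\Lambda$, so do the generators, and the actions move parallel to $\langle\Lambda_-\rangle$.

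\begin{lemma}\label{nf}
There are $A,c>0$ such that the following holds for $K$ large and $\e$ small. Consider an orbit of energy $E$, $K$--lattices $\Z^n=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_l$, and time intervals $[-e^{cK},e^{cK}]\supseteq\cT_1\supseteq\dots\supseteq\cT_l$ during which $\|I_t-I^*\|\le\delta$. Suppose that, for each $i$,
\begin{equation}\label{nonres}
|k\cdot\omega(I_t)|\ge AK\sqrt\e\qquad\mbox{for }t\in\cT_i,\ k\in\Lambda_{i-1}\setminus\Lambda_i,\ \|k\|\le K .
\end{equation}
Then there are affine subspaces $F_1\supset\dots\supset F_l$, parallel to the $\langle\Lambda_i\rangle$, and continuous curves $X_i:\cT_i\to F_i$ with
$$
\|X_i(t)-I_t\|\le\sqrt\e,\qquad |h(X_i(t))-E|\le C\e .
$$
The pair $F_i,X_i$ depends only on the first $i$ lattices and intervals.
\end{lemma}
\proof Put $\gamma=AK\sqrt\e$ and $D_i=\{I_t:t\in\cT_i\}$. The intervals are nested, so $|k\cdot\omega|\ge\gamma$ on $D_i$ for all $k\notin\Lambda_i$ with $|k|\le K$. Starting from $f_0=\e f$, apply the Normal Form Lemma successively to $h+f_{i-1}$ on $D_i$, with lattice $\Lambda_i$ and $r=c4^{-i}A\sqrt\e$. The hypotheses hold for $A$ large.

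After $i$ steps, $H$ has the form $h+f_i+O(\e e^{-2cK})$ on a complex domain, where $f_i=O(\e)$ has harmonics in $\Lambda_i$. Let $I^{(i)}_t$ be the actions of the orbit in these coordinates. The vector $I_t^{(i)}-I_t^{(i-1)}$ belongs to $\langle\Lambda_{i-1}\rangle$ and has length $O(\sqrt\e/A)$, so the orbit stays well inside all the domains. Moreover $h(I_t^{(i)})=E+O(\e)$. By Cauchy's estimate, the component of $I_t^{(i)}$ orthogonal to $\Lambda_i$ varies by $O(\e)$ on $\cT_i$.

By induction, starting from $F_0=\R^n$, the curve $I^{(i)}_t$ stays within $C\e$ of $F_{i-1}$. Hence it stays within $C\e$ of an affine subspace $F_i\subset F_{i-1}$ parallel to $\langle\Lambda_i\rangle$. Let $X_i$ be its orthogonal projection on $F_i$. \qed

\section{The descent argument and proof of stability}

\begin{proposition}\label{main}
There are $B,c_0>0$ such that the following holds for $K$ large. Suppose that the profiles of all admissible inclined planes have type $(m,R)$, and that
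\begin{equation}\label{small}
\e\le c_0R^{m+1}K^{-mn}.
\end{equation}
Then every orbit starting in a fixed small neighbourhood of $I^*$ satisfies $\|I_t-I_0\|\le C/K$ for $|t|\le e^{cK}$.
\end{proposition}

Theorem~\ref{t1} follows. Indeed, by Lemma~\ref{type} the hypothesis holds with $R$ constant and $m$ the integer part of $1+\max\alpha_j$. One takes $K$ proportional to $\e^{-1/(mn)}$ and covers $D$ by finitely many neighbourhoods.

\medskip
\proof The constant $c_0$ is chosen after $B$. By (\ref{small}), any quantity bounded below by $c_BR^{m+1}K^{-mn}$ is then larger than a prescribed multiple of $\e$; we write $\gg\e$. All curves below stay within $C/K$ of $I_0$, and all their drift subspaces satisfy $\|\pi_L\omega(I_0)\|\le C/K$. So \S2 applies to them.

\step{Step 1. The initial resonance.} Put $r=c_BR$, with $c_B$ small. Apply Lemma~\ref{arith} to $\Z^n$ and $u=\omega(I_0)$. Apply it again to $\Lambda'$ and $\pi_{\Lambda'}\omega(I_0)$, and continue as long as the projected frequency is longer than $r$. The numbers $\rho\|u\|$ decrease along this process. Let $\Lambda_1$ be the last lattice obtained, and let $w_1$ be the minimum of $r$ and of the last number $\rho\|u\|$. Then
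\begin{gather*}
\|\pi_{\Lambda_1}\omega(I_0)\|\le w_1,\qquad \frac{c_BR\,K^{-n}}{V(\Lambda_1)}\le w_1\le\frac C{BK},\\
|k\cdot\omega(I_0)|\ge2BKw_1\qquad(k\notin\Lambda_1,\ \|k\|\le K).
\end{gather*}
In particular $w_1^2\ge Rw_1^m\gg\e$.

Suppose, by contradiction, that $\|I_t-I_0\|$ reaches $Bw_1/M$ for some $|t|\le e^{cK}$. Let $\cT_1$ be the interval between $0$ and the first such time. Condition (\ref{nonres}) holds on $\cT_1$, and Lemma~\ref{nf} gives $F_1$ and $X_1$.

\step{Step 2. The inductive statement.} We shall construct lattices and intervals as in Lemma~\ref{nf} such that every $F_i$ is inclined. Let $\Delta_i=s(X_i(\cT_i))$ and
$$
\eta_i=\min\Big(|\Delta_i|^2,\ \inf_F\|g_F\|_{\Delta_i}\Big),
$$
where $F$ runs over {\sl all} admissible inclined planes contained in $F_i$. We shall also have
\begin{align}
\max_{\cT_i}\|\pi_{\Lambda_i}\omega(X_i)\|&\le C|\Delta_i|,\label{S1}\\
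\eta_i&\ge c_BR^{m+1}\big(K^{-n}/V(\Lambda_i)\big)^m .\label{S2}
\end{align}
Note that (\ref{S2}) implies $\eta_i\gg\e$. The dimension drops at each step, and an inclined plane has positive dimension. So this construction gives a contradiction after at most $n$ steps.

The curve $X_1$ has diameter at least $cBw_1$. For $B$ large, Lemma~\ref{diam} shows that $F_1$ is inclined and $|\Delta_1|\ge cBw_1$. The left side of (\ref{S1}) is at most $(B+2)w_1$, so (\ref{S1}) holds for $i=1$. Inequality (\ref{S2}) follows from (\ref{low}). Here and below all intervals of the variable $s$ have length at most $CBr\le cR$, so that Lemma~\ref{poly} applies.

\step{Step 3. The next plane.} Assume the statement for $i$ and put $g_i=g_{F_i}$. By (\ref{prof}), $g_i\le C\e$ on $\Delta_i$, while $\|g_i\|_{\Delta_i}\ge\eta_i\gg\e$. By (\ref{mark}), $g_i\le-\frac12\|g_i\|_{\Delta_i}$ on a subinterval of length $c|\Delta_i|$. Choose a compact interval $\cT'\subseteq\cT_i$ which $s\circ X_i$ maps onto this subinterval. Let $\sigma$ be the minimum of $\|\pi_{\Lambda_i}\omega(X_i)\|$ on $\cT'$, attained at $t_0$. By (\ref{prof}) and (\ref{S1}),
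\begin{equation}\label{sigma}
\sigma^2\ge c\|g_i\|_{\Delta_i}\ge c\eta_i,\qquad \sigma\le C|\Delta_i| .
\end{equation}

Lemma~\ref{arith}, applied to $\Lambda_i$ and $u=\pi_{\Lambda_i}\omega(X_i(t_0))$, gives $L^+$, $\Lambda_{i+1}$ and $\rho$. Put $w=\rho\sigma$. By (\ref{rho}), (\ref{S2}) and (\ref{sigma}),
$$
w^2\ge c\rho^m\eta_i\gg\e .
$$
Let $\cT_{i+1}$ be the largest interval in $\cT'$ containing $t_0$ on which $\|\pi_{L^+}\omega(X_i)\|\le Bw$. Then (\ref{div}) implies (\ref{nonres}), and we obtain $F_{i+1}$ and $X_{i+1}$. There are two cases.
\begin{itemize}
\item[(a)] $\cT_{i+1}=\cT'$. Then $|\Delta_{i+1}|\ge c|\Delta_i|\ge c\sigma\ge cBw$.
\item[(b)] $\|\pi_{L^+}\omega(X_{i+1})\|$ is at most $2w$ at $t_0$ and at least $(B-1)w$ at some $t_1\in\cT_{i+1}$.
\end{itemize}
In both cases $X_{i+1}$ has diameter at least $cBw$. For $B$ large, Lemma~\ref{diam} shows that $F_{i+1}$ is inclined and
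$$
d:=|\Delta_{i+1}|\ge cBw .
$$
This proves (\ref{S1}) for $i+1$, since its left side is at most $(B+1)w$.

\step{Step 4. Comparison of profiles.} We claim that
\begin{equation}\label{key}
\eta_{i+1}\ge c\rho^m\eta_i .
\end{equation}
By (\ref{rho}) this gives (\ref{S2}) for $i+1$ and ends the proof.

We already know that $d^2\ge c\rho^m\eta_i$. Let $\tilde g$ be the profile of an admissible inclined plane contained in $F_{i+1}$. The interval $\Delta_{i+1}$ lies within $2\sqrt\e$ of $\Delta_i$. If $d\ge\rho|\Delta_i|$, then (\ref{doub}) gives
$$
\|\tilde g\|_{\Delta_{i+1}}\ge c\rho^m\|\tilde g\|_{\Delta_i}\ge c\rho^m\eta_i .
$$
Suppose that $d<\rho|\Delta_i|$. For $B$ large we are then in case (b). By (\ref{sigma}), it suffices to rule out the inequality
\begin{equation}\label{absurd}
\|\tilde g\|_{\Delta_{i+1}}\le\rho^m\sigma^2 .
\end{equation}

The plane $F_{i+1}+L^+$ is admissible and inclined, and it lies between $F_{i+1}$ and $F_i$. By (\ref{mono}), its profile $g$ satisfies
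$$
g_i\le g\le\tilde g .
$$
Let $z_0,z_1$ be the values of $s(X_{i+1})$ at $t_0,t_1$. By (\ref{prof}) and (b),
$$
|g(z_0)|\le Cw^2,\qquad |g(z_1)|+g'(z_1)^2\ge cB^2w^2 .
$$
Since $d\ge cBw$, (\ref{mark}) gives $\|g\|_{\Delta_{i+1}}\ge cB^2w^2$. But $g\le C\e$ on $\Delta_{i+1}$. Hence $g(z_2)\le-cB^2w^2$ for some $z_2\in\Delta_{i+1}$.

Let $\hat\Delta$ be the interval of centre $z_0$ and radius $d/\rho<|\Delta_i|$. On $\hat\Delta$ we have $|g_i|\le C\sigma^2$ by (\ref{doub}) and (\ref{sigma}), and $|\tilde g|\le C\sigma^2$ by (\ref{doub}) and (\ref{absurd}). So $|g|\le C\sigma^2$ there, and (\ref{mark}) gives $|g''|\le Cw^2/d^2$. At $z_3=2z_0-z_2$ we obtain
$$
g(z_3)\ge2g(z_0)-g(z_2)-Cw^2\ge(cB^2-C)w^2 .
$$
On the other hand, (\ref{doub}) and (\ref{absurd}) give $g(z_3)\le\tilde g(z_3)\le C\rho^m\sigma^2\le Cw^2$. For $B$ large this is a contradiction, and (\ref{key}) is proved. \qed

\section{Drift along a degenerate resonance}

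We now prove Theorem~\ref{t4}; the notation of \S\S2--4 is no longer in force. Put $N=n-1$, and let $(q,\phi)\in\T\times\T^N$ be the angles conjugate to $(x,J)$. Set
$$
\ell=\e^{1/m},\qquad K=C_0\,\ell^{-1/p},
$$
with $C_0$ a large constant. The letter $\Pi$ stands for a bound of the form $\e^{-C}$, where $C$ may change from line to line.

\step{Step 1. The path and the pendulum.} Put $\Omega=\partial_Jh$ and $b=\partial_x\partial_Jh$. On $S$ we have $\omega=(0,\Omega)$ and $\partial_x\omega=(0,b)$. Since $Q_I$ is non--degenerate, $\Omega$ and $b$ are linearly independent, and the direction of $\Omega$ defines an immersion of $S$. After relabelling, $\Omega_2/\Omega_1,\dots,\Omega_{p+1}/\Omega_1$ are local coordinates on $S$.

Freeze the first $p-1$ of these coordinates at a badly approximable vector $\xi$; such vectors are dense. We obtain a compact arc $(x(\tau),J(\tau))$ in $S$. It is not parallel to the $x$ axis, because $\partial_x^mh\ne0$. After shortening it, we may assume that $J(\tau)$ is an embedding.

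At $(x(\tau)+\ell,J(\tau))$, both $h-E$ and $\partial_xh$ are $O(\ell^{m-1})$. By the independence of $\Omega$ and $b$, there is an arc $J_\ell(\tau)$, at $C^1$ distance $O(\ell^{m-1})$ from $J(\tau)$, such that
$$
h=E,\quad\partial_xh=0\qquad\mbox{at }(x(\tau)+\ell,J_\ell(\tau)).
$$
Call this arc $\cJ$. Changing $H$ into $-H$ if necessary, for $|x-x(\tau)-\ell|\le\ell/2$ and $\|J-J_\ell(\tau)\|\le\e$ we have
\begin{equation}\label{scale}
\partial_x^2h\asymp\e\ell^{-2},\qquad |\partial_x^lh|\le C_l\,\e\ell^{-l}\quad(l\ge1).
\end{equation}

Let $x_*(J)$ be the minimum point of $h(\cdot,J)$ in this range. Put $h_*(J)=h(x_*(J),J)$ and $\Omega_*=\nabla h_*$, so that $h_*=E$ on $\cJ$. If $y\perp\Omega_*$, the vector $u=(\nabla x_*\cdot y,\,y)$ is orthogonal to $\omega$, and $D^2h\,u=(0,D^2h_*\,y)$. The non--degeneracy of $Q_I$ therefore gives
\begin{equation}\label{twist}
\|D^2h_*\,y-\lambda\Omega_*\|\ge c(\|y\|+|\lambda|)\qquad(y\perp\Omega_*,\ \lambda\in\R).
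\end{equation}

We shall take
$$
H=h(x,J)-(1-\cos q)\big(c_1\e-\mu G(q,\phi)\big),
$$
where $c_1>0$ is a small constant and $\mu,G$ are chosen in Step 3. For $\mu=0$ there is a separatrix $x=x^0(q,J)$, $0<q<2\pi$, defined by
$$
h(x^0,J)-h_*(J)=c_1\e(1-\cos q),\qquad 0<x^0-x_*\le\ell/4 .
$$
Let $W=\partial_xh(x^0,J)$ be the value of $\dot q$ on it. Define
\begin{gather*}
\Theta(q,J)=\int_\pi^q\frac{\partial_Jh(x^0,J)}W\,dq',\\
\cM_J(\phi)=\int_0^{2\pi}\frac{1-\cos q}W\,G(q,\phi+\Theta)\,dq .
\end{gather*}
Thus $\cM_J$ is the Melnikov potential. By (\ref{scale}) and the Morse lemma, $W/\sin(q/2)$ is smooth and of order $\e/\ell$, with first derivatives at most $\Pi$. In particular $\|\partial_J\Theta\|\le\Pi(1+|\log\sin(q/2)|)$.

\step{Step 2. Resonances crossed by the separatrix.} Put
$$
a_{lk}(J)=\int_0^{2\pi}\frac{1-\cos q}W\,e^{i(lq+k\cdot\Theta)}dq,\qquad l_0=\lceil\log^2\e\rceil .
$$
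{\sl For each $J\in\cJ$ there are independent vectors $k_1,\dots,k_N\in\Z^N$, of length at most $CK$, such that}
\begin{equation}\label{coef}
\max_{|l|\le l_0}|a_{lk}(J)|\ge1/\Pi\qquad\mbox{for all }k=\sum n_ik_i,\quad n_i\in\{1,2,3,4\}.
\end{equation}

Let $J=J_\ell(\tau)$, and evaluate $\Omega$ and $b$ at $(x(\tau),J(\tau))$. Since $\xi$ is badly approximable, the transference theorem \cite[Ch.~V, Theorem VI]{Ca} says the following. For every $\zeta\in\R$ and $K'\ge1$ there is $k'\in\Z^{p-1}$ with $\|k'\|\le CK'$ and ${\rm dist}(k'\cdot\xi-\zeta,\Z)\le CK'^{\,1-p}$. For $p=1$ this is trivial.

Take $K'=\ell^{-1/p}$. Given $z\perp\Omega$, round $Kz$ to an integer vector and then correct its first $p$ coordinates in this way. It follows that the points
$$
\Big(\frac{\pi_{\Omega^\perp}k}K,\ \frac{k\cdot\Omega}{K\ell}\Big),\qquad k\in\Z^N,
$$
come within $C/C_0$ of every point of a fixed bounded subset of $\Omega^\perp\times\R$.

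Put $X(q)=(x^0(q,J)-x(\tau))/\ell$. On $[\pi/6,5\pi/6]$ we have $X'\asymp1$, and the higher derivatives are bounded. For $c$ small, the convex cone
$$
k\cdot b>c\|k\|,\qquad X(\pi/3)\le-\frac{k\cdot\Omega}{\ell\;k\cdot b}\le X(2\pi/3)
$$
contains, in the above coordinates, a ball of fixed radius at distance $\asymp1$ from the origin. So, for $C_0$ large, it contains $N$ independent integer vectors $k_i$ of length $\asymp K$. It also contains the combinations $k$ in (\ref{coef}).

For such a $k$, the function
$$
\frac{k\cdot\partial_Jh(x^0,J)}{K\ell}=\frac{k\cdot\Omega}{K\ell}+X(q)\frac{k\cdot b}K+O(\ell)
$$
has derivative $\asymp1$ and bounded higher derivatives on $[\pi/6,5\pi/6]$. It vanishes at one point $q_0\in[\pi/4,3\pi/4]$. Hence on this interval $k\cdot\Theta=\lambda\psi+{\rm const}$, where $\lambda=K\ell^2/\e\ge\e^{-1/3}$ and $\psi$ has bounded derivatives and a single, uniformly non--degenerate critical point $q_0$.

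Replace $e^{ilq}$ in $a_{lk}$ by $\cos^{2l_0}((q-q_0)/2)$. This is a trigonometric polynomial of degree $l_0$, and the moduli of its coefficients add up to $1$. Its $j$--th derivative is at most $l_0^j$, and outside any fixed neighbourhood of $q_0$ it is smaller than every power of $\e$. By stationary phase, the resulting integral has modulus at least $c(\ell/\e)\lambda^{-1/2}$. This proves (\ref{coef}).

\step{Step 3. Choice of the perturbation.} Let
$$
G={\rm Re}\sum_{|l|\le l_0,\ \|k\|\le CK}c_{lk}\,e^{i(lq+k\cdot\phi)},
$$
where the $c_{lk}$ are independent standard complex Gaussian variables. With probability close to $1$, all $|c_{lk}|\le1/\e$. In that event the $\phi$--derivatives of $\cM_J$ up to order four, and their first $J$--derivatives, are at most $\Pi$.

For $J\in\cJ$, $\phi\in\T^N$ and a unit vector $v$, consider the Gaussian vector
$$
\Xi=\big(\nabla\cM_J,\ D^2\cM_J\,v,\ D^3\cM_J(v,v,v)\big)(\phi)\in\R^{2N+1}.
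$$
A unit linear functional of $\Xi$ has the form $\mathcal P(\partial_\phi)\cM_J$, where $\mathcal P$ is a polynomial of degree at most three and norm $\asymp1$. Its variance is $\frac12\sum|a_{lk}|^2|\mathcal P(ik)|^2$. The integer matrix $(k_1,\dots,k_N)$ has an inverse of norm at most $\Pi$. By interpolation, $|\mathcal P(ik)|\ge1/\Pi$ for one of the vectors $k$ in (\ref{coef}). So the variance is at least $1/\Pi$, and the density of $\Xi$ is at most $\Pi$.

The parameters $(J,\phi,v)$ range over a set of dimension $2N$. Take a net of mesh $d$ in it. The probability that all $|c_{lk}|\le1/\e$ and $\|\Xi\|\le d$ somewhere is at most $Cd^{-2N}\cdot\Pi\, d^{2N+1}$. This is less than $\frac12$ if $d$ is a suitable power of $\e$. We may therefore fix $G$ with $|c_{lk}|\le1/\e$ and $\|\Xi\|\ge1/\Pi$ everywhere.

Let $\phi_J$ be a maximum point of $\cM_J$, and let $v$ be a unit eigenvector of the Hessian there, with eigenvalue $-\lambda\le0$. Taylor's formula and maximality give $|D^3\cM_J(v,v,v)|\le\Pi\sqrt\lambda$. The lower bound on $\Xi$ forces $\lambda\ge1/\Pi$. Thus
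\begin{equation}\label{morse}
\nabla\cM_J(\phi_J)=0,\qquad\|D^2\cM_J(\phi_J)^{-1}\|\le\Pi\qquad(J\in\cJ).
\end{equation}
Finally we set $\mu=e^{-C_1K}$, with $C_1$ so large that $|H-h|_{s_0}\le\e$. Every positive power of $\mu$ is then much smaller than $1/\Pi$.

\step{Step 4. One turn of the pendulum.} Put $\kappa=\mu^{1/5}$. Let $\Sigma$ be the part of $\{H=E,\ q=\pi\}$ which lies near the separatrix and on which ${\rm dist}(J,\cJ)<\kappa^4$. We use $(J,\phi)$ as coordinates on $\Sigma$, with $\phi$ lifted to $\R^N$. We follow an orbit from $\Sigma$ for at most one turn, and only while $\dot q>0$. Conservation of energy reads
\begin{equation}\label{energy}
E-h_*(J)=\big(h-h_*(J)\big)-(1-\cos q)(c_1\e-\mu G).
\end{equation}

Let $z$ be the difference between $q$ and the nearest multiple of $2\pi$. For $|z|\ge1$ we have $\dot q\ge1/\Pi$. For $|z|\le1$, the identity $\ddot q=\partial_x^2h\,\dot x+\partial_x\partial_Jh\cdot\dot J$ gives
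\begin{equation}\label{hyp}
\ddot z=\chi(t)\,z,\qquad 1/\Pi\le\chi\le\Pi .
\end{equation}
Integrating (\ref{hyp}) on each side of $z=0$, we get $\int|z|\,dt\le\Pi$. Now $\|\dot J\|\le\Pi\mu z^2$. So $J$ changes by at most $\Pi\mu$ in all, and by at most $\Pi\mu\kappa$ while $|z|\le\kappa$. Together with (\ref{energy}), this keeps the orbit in the range of (\ref{scale}).

Let $Y^-$ and $Y^+$ be the values of $J$ at $q=\kappa$ and $q=2\pi-\kappa$. Between these angles, (\ref{energy}) gives $x=x^0+O(\Pi\kappa^3)$ and $1/\dot q=1/W+O(\Pi\kappa)$. Thus $Y^\pm$ are continuous functions on $\Sigma$. Integrating the equations with $q$ as independent variable, we obtain
\begin{equation}\label{kick}
Y^+-Y^-=-\mu\nabla\cM_J(\phi)+O(\Pi\mu\kappa).
\end{equation}

By (\ref{hyp}), there are three possibilities after $q=2\pi-\kappa$. The orbit may cross $q=2\pi$ and reach $q=3\pi$ at a time $T$; it may turn back; or $(z,\dot z)$ may tend to $0$. Put $\vartheta=1/T$ in the first case and $\vartheta=0$ otherwise. The first two cases are open, and $T\to\infty$ near the third. So $\vartheta$ is continuous on $\Sigma$.

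Put $e^+=E-h_*(Y^+)$ and $T_0=\mu^{-2}$. While $|z|\le\kappa$, the left side of (\ref{energy}) is $e^++O(\Pi\mu\kappa)$. It is non--negative at a crossing. If it exceeds $\mu\kappa$, then $\dot z^2\ge\mu\kappa/\Pi$. Hence, for a suitable $\Pi$,
\begin{equation}\label{sign}
e^+<-\Pi\mu\kappa\ \Rightarrow\ \vartheta=0,\qquad e^+>\Pi\mu\kappa\ \Rightarrow\ \vartheta T_0>2 .
\end{equation}

If the orbit returns, the next value of $Y^-$ is $Y^++O(\Pi\mu\kappa)$. Moreover $\dot\phi=\Omega_*(J)+O(\Pi\dot q)$, and the time spent in $|z|\ge\kappa$ is at most $\Pi/\kappa$. So the angle at the return is
\begin{equation}\label{angle}
\phi'=\phi+T\big(\Omega_*(Y^+)+O(\Pi\mu\kappa)\big)+O(\Pi).
\end{equation}

\step{Step 5. The drifting orbit.} Put $\beta=\mu^{11/10}$ and $\eta=\mu^{1/20}$, so that
$$
\Pi\mu\kappa\ll\beta=\mu\eta^2\ll\mu\eta/\Pi .
$$
Choose at most $C/\beta$ points $J_0,J_1,\dots$ running from one end of $\cJ$ to the other, with $\|J_{i+1}-J_i\|\le\beta$. We construct bounded open sets $D_0\supseteq D_1\supseteq\dots$ in $\R^N$ with the following properties. For $y\in\overline D_i$, the orbit starting at $(y,0)\in\Sigma$ returns $i$ times to $\Sigma$, each turn lasting at most $2T_0$. At the $i$--th return, $\phi$ lies in a unit ball independent of $y$, and
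\begin{equation}\label{cover}
\|Y^+-J_i\|\le\beta\ \mbox{ with equality on }\partial D_i,\qquad \deg(Y^+,D_i,J_i)\ne0 .
\end{equation}

For $i=0$ we have $Y^+=y+O(\Pi\mu)$ on the ball $\|y-J_0\|\le\kappa^4/2$. We let $D_0$ be the part of this ball where $\|Y^+-J_0\|<\beta$.

Suppose that $D_i$ is given. Write $\Omega_i=\Omega_*(J_i)$, let $\hat y$ be the projection of $Y^+-J_i$ on $\Omega_i^\perp$, and put
$$
Z=(\hat y,\ \vartheta T_0-1).
$$
We have $e^+=-\Omega_i\cdot(Y^+-J_i)+O(\Pi\beta^2)$. At a point of $\partial D_i$ where $\hat y=0$, this has size $\asymp\beta$, so by (\ref{sign}) it has the sign of $\vartheta T_0-1$. The linear homotopy from $Z$ to $(\hat y,-\Omega_i\cdot(Y^+-J_i))$ therefore has no zero on $\partial D_i$. Hence $Z$ has non--zero degree at $0$ on $D_i$, and by excision also on
$$
D'=\{y\in D_i:\ |\vartheta T_0-1|<\tfrac12\}.
$$
On $\overline{D'}$, (\ref{sign}) gives $Y^+-J_i=\hat y+O(\Pi\mu\kappa)$. In particular $\|Z\|\ge\beta/2$ on $\partial D'$.

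Choose a lift $\phi^\sharp$ of $\phi_{J_{i+1}}$, independent of $y$, with $\phi^\sharp=\phi+T_0\Omega_i+O(1)$. By (\ref{angle}), on $\overline{D'}$,
$$
\vartheta\,(\phi'-\phi^\sharp)=D^2h_*(J_i)\,\hat y-(\vartheta T_0-1)\,\Omega_i+O(\Pi\mu\kappa).
$$
By (\ref{twist}), $\deg(\phi',D',\phi^\sharp)\neq0$, and $\|\phi'-\phi^\sharp\|\ge c\beta T_0>1$ on $\partial D'$. So the degree is also non--zero on $D''=\{y\in D':\|\phi'-\phi^\sharp\|<\eta\}$, and $\|\phi'-\phi^\sharp\|=\eta$ on $\partial D''$.

By (\ref{kick}), the next value of $Y^+$ satisfies, on $\overline{D''}$,
$$
Y^+_{\rm next}-J_{i+1}=-\mu\,D^2\cM_{J_{i+1}}(\phi^\sharp)(\phi'-\phi^\sharp)+O(\Pi\beta).
$$
By (\ref{morse}), the first term has length at least $\mu\eta/\Pi$ on $\partial D''$ and dominates the error. Hence
$$
D_{i+1}=\{y\in D'':\ \|Y^+_{\rm next}-J_{i+1}\|<\beta\}
$$
satisfies (\ref{cover}) and the other requirements.

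The last set $D_i$ is not empty. Any of its points gives an orbit which follows $\cJ$ from end to end in a time at most $CT_0/\beta\le\mu^{-4}=e^{4C_1K}$. This proves Theorem~\ref{t4}. \qed

\section{Contacts and conclusion of the proofs}

\noindent{\bf Proof of Corollary~\ref{cor}.} Take linear coordinates $(x,y,J)$ with $L=\{J=0\}$ and $L_0=\{x=0,J=0\}$. Put $z=(x,J)$, solve $\partial_yh=0$ for $y=Y(z)$, and let $\bar h(z)=h(x,Y(z),J)$. At the contact, $\partial_x\bar h=\dots=\partial_x^{m-1}\bar h=0\ne\partial_x^m\bar h$.

For $l\le m-2$ the differential of $\partial_x^l\bar h$ is $l!\,\omega_l$, whose $x$ component vanishes. The differential of $\partial_x^{m-1}\bar h$ has a non--zero $x$ component. So these $m$ differentials are independent. By the implicit function theorem, every subspace near $L$ carries a nearby regular contact of the same order. We may thus assume that $L$ and $L_0$ are rational, and that the coordinates come from a matrix in $GL_n(\Z)$.

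The function $\bar h$ has $n-j+1$ variables. Its form $Q$ is non--degenerate, being a Schur complement of that of $h$. It satisfies the hypothesis of Theorem~\ref{t4} with $p=n-j+1-m$. Let $\bar f(\psi)$ be the resulting perturbation, where $\psi$ is conjugate to $z$. Let $\theta$ be conjugate to $y$, and put
$$
f=\bar f(\psi)+\sum_{i=1}^{j-1}\sin\theta_i\ \nabla Y_i(z)\cdot\nabla\bar f(\psi).
$$
Its analytic norm is bounded uniformly in $\e$ on a fixed domain. On $\{y=Y(z),\ \theta=0\}$, the equations of $h+\e f$ give $\dot\theta=0$ and $\dot y_i=\nabla Y_i\cdot\dot z$. This manifold is therefore invariant, and the flow on it is that of $\bar h+\e\bar f$. \qed

\noindent{\bf Proof of Theorem~\ref{t3}(i).} Suppose that $Q_I$ were degenerate on an open part of a level of $h$. The Gauss map of the level would then be constant along some curve. This curve would lie in a tangent hyperplane and consist of critical points of the restriction of $h$ to it, contrary to steepness. So $Q_I$ is non--degenerate and indefinite on some open set.

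Over this set, consider the manifold of pairs $(I,v)$ with $v\ne0$ and $\omega\cdot v=D^2h(v,v)=0$. If $D^3h(v,v,v)$ vanished on it, the vector field $(v,0)$ would be tangent to it. Then $\omega(I+tv)\cdot v=0$ for all small $t$, again contrary to steepness. Hence there is a contact of rank $1$ and order $3$. It is regular, because $\omega$ and $D^2h\,v$ are independent. Corollary~\ref{cor} applies. \qed

\noindent{\bf Proof of Theorem~\ref{t2}.} (i) In (\ref{contact}), the coefficient of $s^3$ in $h\circ\gamma$ is $\frac16D^3h(v,v,v)$. So all contacts have order $3$, and the lower bound follows from Lemma~\ref{type} and Theorem~\ref{t1}.

By hypothesis, some $Q_I$ is not definite. If it is semidefinite, with kernel $\R v$, then $Q_{I+tv}$ takes the value $tD^3h(v,v,v)+O(t^2)$ on a vector $v+O(t^2)$. It is thus indefinite for small $t$ of the right sign. The upper bound now follows from Theorem~\ref{t3}(i).

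(ii) Near the origin, let
$$
h=z-xy+\|w\|^2+x^m+y^m,\qquad w\in\R^{n-3}.
$$
The form $Q$ is non--degenerate and $\nu=1$. For a contact at the origin we have $v_xv_y=\|v_w\|^2\ge0$ and $\gamma(s)=sv+O(s^{m-1})$. So the order is $m$, with $g_m=v_x^m+v_y^m\ne0$. By Lemma~\ref{type}, $m(h)=m$ on a small ball. Apply Theorem~\ref{t1}, and Theorem~\ref{t4} with $S=\{x=y=h=0\}$, which has dimension $n-3$.

(iii) Theorem~\ref{t1} gives $a(h)\ge1/(mn)$. Lemma~\ref{A1} and Proposition~\ref{main}, used with type $(n+2,K^{-n})$, give
\begin{equation}\label{gen}
a(h)\ge\frac1{n(2n+5)}\qquad\mbox{for almost every $h$ with }\nu\le1 .
\end{equation}
This proves the lower bounds.

Let $3\le m'\le m$ be an integer with $\frac32(m'-1)<n$, and take a contact $(I,L)$ of order at least $m'$. Since $\nu\le1$, $Q_I$ is definite on $L_0$, say positive. Put $l=\lfloor(m'-1)/2\rfloor$, and let $L'$ be the span of $\gamma'(0),\dots,\gamma^{(l)}(0)$. The Taylor polynomial of degree $l$ of $\gamma$ lies in $I+L'$. So the minimum of $h$ on the slice $I+sv+(L_0\cap L')$ lies between $h(\gamma(s))$ and $h(\gamma(s))+Cs^{2l+2}$. Hence $(I,L')$ is a contact of rank at most $l$ and order at least $m'$. Lemma~\ref{A2} and Corollary~\ref{cor} give
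$$
a(h)\le\frac1{m'\big(n-\frac32(m'-1)\big)} .
$$
Take $m'=m$ for the first upper bound, and $m'=\min\big(m,\max(3,\lfloor n/3\rfloor)\big)$ for the second. \qed

\noindent{\bf Proof of Theorem~\ref{t3}(ii), (iii).} (ii) A null vector of $Q_I$ defines a contact of rank $1$. By Lemma~\ref{A2} and Corollary~\ref{cor}, $a(h)\le1/(3(n-3))$. This suffices for $\nu<80$. For $\nu\ge80$, apply Corollary~\ref{cor} to the contact of Lemma~\ref{B1}, noting that $\nu\le n/2$.

(iii) Let $m=\lfloor n/2\rfloor$ and
$$
h=z+x^m+\sum_{l=1}^{m-2}y_lx^l+\sum_{l=2}^{n-2}y_l^2 .
$$
Near the origin $\nu=1$, and the $x$ axis is a regular contact of order $m$. By the implicit function theorem, these properties persist under $C^m$--small perturbations on a small ball. Corollary~\ref{cor} gives $a(h)\le1/(m(n-m))$, and the lower bound is (\ref{gen}). \qed

\appendix
\section{Two generic properties}

\begin{lemma}\label{A1}
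For almost every $h$, near each point where $\nu\le1$ and for all large integers $K$, the profiles of the admissible inclined planes have type $(n+2,K^{-n})$.
\end{lemma}
\proof The data $\omega^*,e,\theta,\delta,B$ can be kept fixed when the point and the polynomial $P$ vary in small balls. By a countable covering it is enough to consider one pair of such balls. Put $m=n+2$ and $R=K^{-n}$.

Let $L$ be the direction of an admissible inclined plane, $j=\dim L$ and $L_0=L\cap e^\perp$. Let $\xi$ be the vector field with values in $L$ defined by $e\cdot\xi=1$ and $\pi_{L_0}D^2h\,\xi=0$. Then $g_F^{(l)}=(\xi^lh)\circ\gamma_F$. If a plane parallel to $L$ fails to have type $(m,R)$, the Lipschitz map
$$
\Psi=(\pi_{L_0}\omega,\ \xi h,\ \dots,\ \xi^mh)
$$
is $O(R)$ at some point $I$ of a fixed net of mesh $R$.

Add to $P$ a linear form with gradient in $L_0$ and a combination of the functions $(s-s(I))^l/l!$, $1\le l\le m$. This does not change $\xi$. It changes $\Psi(I)$ by a triangular linear map of the coefficients, with unit diagonal. So the polynomials with $\Psi(I)=O(R)$ have measure $O(R^{j-1+m})$.

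There are $O(R^{-n})$ points in the net and $O(K^{nj})=O(R^{-j})$ subspaces $L$. The exceptional set thus has measure $O(R^{m-n-1})=O(K^{-n})$, and the Borel--Cantelli lemma applies. \qed

\begin{lemma}\label{A2}
For almost every $h$ the following holds whenever $m\ge3$ and $j+m\le n$. Every contact of rank $j$ and order at least $m$ is a limit of regular contacts of rank $j$ and order $m$.
\end{lemma}
\proof Let $\mathcal S$ be the set of triples $(P,I,L)$ such that $(I,L)$ is a contact of $h_0+P$ of rank $j$ and order at least $m$. Locally, choose linear coordinates $(x,y,J)$ centred at $I$ and depending analytically on $L$, with $L=\{J=0\}$ and $h_{yy}$ invertible. Put $\xi=\partial_x-(h_{yy}^{-1}h_{yx})\cdot\partial_y$. Then $\mathcal S$ is defined by
$$
\partial_yh=0,\qquad\xi h=\dots=\xi^{m-1}h=0 .
$$
As in the previous proof, these equations are independent with respect to $P$. So $\mathcal S$ is an analytic manifold.

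Adding to $P$ multiples of $x^m$, of $x^lJ_i$ with $0\le l\le m-2$, and of $J_iJ_k$ keeps us in $\mathcal S$. These terms change freely $g_m$, the $J$ components of $\omega_0,\dots,\omega_{m-2}$, and the $xJ$ and $JJ$ blocks of the Hessian. Since $\dim J\ge m$, arbitrarily small such changes make the contact regular of order $m$. The remaining triples therefore form an analytic subset of $\mathcal S$ with empty interior, which has measure zero. By the theorems of Sard and Fubini, for almost every $P$ the fibre of $\mathcal S$ over $P$ is a manifold in which this subset has measure zero. \qed

\section{Contacts forced by the signature}

\begin{lemma}\label{B1}
For almost every $h$, if some $Q_I$ has at least $\nu\ge80$ eigenvalues of each sign, there is a regular contact of order $\lfloor\nu/20\rfloor$ and rank at most $\nu/10$.
\end{lemma}
\proof {\bf Step 1.} We may take $I\in\mathbb Q^n$ and, for almost every $h$, $Q=Q_I$ non--degenerate. Choose a $\nu$--dimensional subspace $Z$ on which $Q$ vanishes, as a measurable function of the two--jet of $h$ at $I$. Put $C_v=D^3h(v,\cdot,\cdot)$.

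For fixed $v\in Z\setminus\{0\}$, the map from cubic forms to the symmetric forms $C_v|_Z$ is onto. Forms of corank greater than $\sqrt{2\nu}$ have codimension greater than $\nu$. So, for almost every $h$, all the forms $C_v|_Z$ with $v\neq0$ have corank at most $\sqrt{2\nu}$.

The number $C_v(v,v)$ and the median of the eigenvalues of $C_v|_Z$ are odd continuous functions of $v$. By the Borsuk--Ulam theorem they have a common zero on the unit sphere of $Z$. Since $\nu/2-\sqrt{2\nu}\ge\nu/4$, we obtain a contact $(I,\R v)$ of order at least $4$ with the following property.
\begin{itemize}
\item[($*$)] $Q$ is non--degenerate, and it vanishes on a $\nu$--dimensional subspace $Z$ on which $C_v$ has at least $\nu/4$ eigenvalues of each sign.
\end{itemize}
This property is open in $(I,v)$.

\step{Step 2.} Let $4\le m\le\nu/20$, and suppose that we have a contact of order at least $m$ and rank $j\le2m-7$ satisfying ($*$). By Lemma~\ref{A2} we may assume that it is regular of order $m$. We shall raise its order by adding at most two vectors to $L_0$, without changing $I$ and $v$. The lemma then follows by induction.

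Put $l=\lfloor m/2\rfloor\ge2$ and, with the notation (\ref{contact}),
\begin{gather*}
W=\{u:\ \omega_0\cdot u=\dots=\omega_{l-1}\cdot u=0,\ \ Q(u,L_0)=0\},\\
W_0=W\cap\omega_l^\perp .
\end{gather*}
The vectors $\omega_0,\dots,\omega_l$ are independent and orthogonal to $L_0$, and $Q$ is non--degenerate on $L_0$. Hence $W_0\ne W$. The codimension of $W_0$ in $\omega_0^\perp$ is at most $j+l-1<\nu/8$. Also $Q(v,W)=0$, because $\omega_1=D^2h\,v$.

Enlarge $L_0$ by a subspace $W'\subseteq W$ on which $Q$ is non--degenerate. Let $w\in W'$ satisfy $Q(w,u)=\omega_l\cdot u$ for all $u\in W'$. The new critical curve is $\gamma(s)-s^lw+O(s^{l+1})$, and the value of $h$ on it is
\begin{equation}\label{newg}
h(\gamma(s))-\tfrac12Q(w,w)\,s^{2l}+\big(\tfrac12C_v(w,w)-\omega_{l+1}\cdot w\big)s^{2l+1}+O(s^{2l+2}).
\end{equation}

Suppose that $m=2l$. As $Q$ is indefinite on $W_0$, there is $u\in W$ with $\omega_l\cdot u=1$ and $Q(u,u)=1/(2g_m)$. For $W'=\R u$ we have $Q(w,w)=2g_m$, and the term of order $m$ in (\ref{newg}) cancels.

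Suppose that $m=2l+1$. By ($*$), $Z\cap W_0$ contains a subspace of dimension greater than $\nu/8$ on which $g_mC_v$ is negative definite. The kernel of $Q|_{W_0}$ has dimension less than $\nu/8$, so we can choose $w$ in this subspace and outside the kernel. Rescale $w$ so that
$$
g_m-\omega_{l+1}\cdot w+\tfrac12C_v(w,w)=0 .
$$
Then choose $u\in W$ with $\omega_l\cdot u=Q(u,w)=1$. Since $Q(w,w)=\omega_l\cdot w=0$, the plane $W'$ spanned by $u$ and $w$ is non--degenerate, and $w$ is the vector associated with it. The term of order $m$ in (\ref{newg}) cancels again. \qed

\begin{thebibliography}{99}
\small
\bibitem{A} V.~I. Arnold, Instability of dynamical systems with several degrees of freedom, Soviet Math. Dokl. 5 (1964), 581--585.
\bibitem{BMM} S. Barbieri, J.-P. Marco, J.~E. Massetti, Analytic smoothing and Nekhoroshev estimates for H\"older steep Hamiltonians, Comm. Math. Phys. 396 (2022); arXiv:2209.00612.
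\bibitem{BFG} G. Benettin, F. Fass\`o, M. Guzzo, Nekhoroshev--stability of $L_4$ and $L_5$ in the spatial restricted three--body problem, Regul. Chaotic Dyn. 3 (1998), no.~3, 56--72.
\bibitem{BG} G. Benettin, G. Gallavotti, Stability of motions near resonances in quasi--integrable Hamiltonian systems, J. Stat. Phys. 44 (1986), 293--338.
\bibitem{Be} U. Bessi, An approach to Arnold's diffusion through the calculus of variations, Nonlinear Anal. 26 (1996), 1115--1135; Arnold's example with three rotators, Nonlinearity 10 (1997), 763--781.
\bibitem{BM} A. Bounemoura, J.-P. Marco, Improved exponential stability for near--integrable quasi--convex Hamiltonians, Nonlinearity 24 (2011), 97--112.
\bibitem{Ca} J.~W.~S. Cassels, An Introduction to Diophantine Approximation, Cambridge University Press, 1957.
\bibitem{CFG} L. Chierchia, M.~A. Faraggiana, M. Guzzo, On steepness of 3--jet non--degenerate functions, Ann. Mat. Pura Appl. 198 (2019), 2151--2165.
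\bibitem{CLSV} B.~V. Chirikov, M.~A. Lieberman, D.~L. Shepelyansky, F.~M. Vivaldi, A theory of modulational diffusion, Physica D 14 (1985), 289--304.
\bibitem{E} R.~W. Easton, Orbit structure near trajectories biasymptotic to invariant tori, in: Classical Mechanics and Dynamical Systems, Dekker, 1981, 55--67.
\bibitem{GCB} M. Guzzo, L. Chierchia, G. Benettin, The steep Nekhoroshev's theorem, Comm. Math. Phys. 342 (2016), 569--601; arXiv:1403.6776.
\bibitem{L} P. Lochak, Canonical perturbation theory via simultaneous approximation, Russian Math. Surveys 47 (1992), no.~6, 57--133.
\bibitem{LN} P. Lochak, A.~I. Neishtadt, Estimates of stability time for nearly integrable systems with a quasiconvex Hamiltonian, Chaos 2 (1992), 495--499.
\bibitem{N73} N.~N. Nekhoroshev, Stable lower estimates for smooth mappings and for gradients of smooth functions, Math. USSR Sb. 19 (1973), 425--467.
\bibitem{N77} N.~N. Nekhoroshev, An exponential estimate of the time of stability of nearly--integrable Hamiltonian systems, Russian Math. Surveys 32 (1977), no.~6, 1--65.
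\bibitem{Ni04} L. Niederman, Exponential stability for small perturbations of steep integrable Hamiltonian systems, Ergodic Theory Dynam. Systems 24 (2004), 593--608.
\bibitem{Ni07} L. Niederman, Prevalence of exponential stability among nearly integrable Hamiltonian systems, Ergodic Theory Dynam. Systems 27 (2007), 905--928.
\bibitem{P} J. P\"oschel, Nekhoroshev estimates for quasi--convex Hamiltonian systems, Math. Z. 213 (1993), 187--216.
\bibitem{ZZ} J. Zhang, K. Zhang, Improved stability for analytic quasi--convex nearly integrable systems and optimal speed of Arnold diffusion, Nonlinearity 30 (2017), 2918--2929.
\bibitem{Z} K. Zhang, Speed of Arnold diffusion for analytic Hamiltonian systems, Invent. Math. 186 (2011), 255--290.
\end{thebibliography}

\end{document}
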